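# Lenard–Balescu thermalization from particle dynamics with polynomially small noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tagged particle moves in a gas of density $N$ at thermal equilibrium. All particles interact through a smooth pair potential of strength $1/N$ and are coupled to a heat bath with friction $\nu$. At high temperature, we prove that on the timescale $t\sim N$ the tagged velocity converges to the Lenard–Balescu diffusion, collective screening included, whenever $N^{-c_0d}\le\nu\ll N^{-1}$. Here $d$ is the space dimension and $c_0>0$ is universal. No hierarchy is truncated and all kinetic times are reached. In large dimension the noise may be smaller than any prescribed power of $N$, and thus too weak to displace a free particle during the whole evolution. The proof uses no Dyson expansion. We show that the density stays close to the functions in which no two correlated particles are about to collide, by projecting on such functions repeatedly.

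## 1. Introduction

### 1.1. General overview

The $d$-dimensional torus of side $L=N^{p_0}$, with $p_0\ge2$ fixed, contains a tagged particle with label $0$ and $n$ background particles. They obey

$$dX_j=V_j\,dt,\qquad dV_j=-\frac1N\sum_{l=0}^n\nabla\mathcal V(X_j-X_l)\,dt-\nu\beta V_j\,dt+\sqrt{2\nu}\,dW_j,\tag{1.1}$$

where the $W_j$ are independent Brownian motions. For $\nu=0$ these are Newton's equations in the mean-field scaling. Initially, the background follows the grand canonical Gibbs measure with inverse temperature $\beta$ and density $N$. Its velocities are therefore independent, with density $M(v)=(\frac\beta{2\pi})^{d/2}e^{-\beta|v|^2/2}$. The tagged particle starts independently, with uniform position and velocity density $f^\circ$.

The force on a particle is then a fluctuation of size $N^{-1/2}$, and velocities evolve on the timescale $t=N\tau$. The theory of Lenard and Balescu [1, 12] predicts that the law of $V_0(N\tau)$ solves, in the limit,

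$$\partial_\tau f=\operatorname{div}\big((\kappa\operatorname{Id}+A)(\nabla+\beta v)f\big),\qquad f|_{\tau=0}=f^\circ,\tag{1.2}$$

where $\kappa=\lim N\nu$ and

$$A(v)=\iint(k\otimes k)\,\pi\hat{\mathcal V}(k)^2\,\frac{\delta(k\cdot(v-v_*))}{|\varepsilon(k,k\cdot v)|^2}\,M(v_*)\,\frac{dk\,dv_*}{(2\pi)^d},\qquad \varepsilon(k,\omega)=1+\hat{\mathcal V}(k)\int\frac{k\cdot\nabla M(v_*)}{\omega-k\cdot v_*-i0}\,dv_*.\tag{1.3}$$

For Newton's equations on a fixed torus, Duerinckx and Saint-Raymond [7] identified the corresponding collision operator at times $N^a$ with $a<\frac1{18}$; see also [5]. The timescale $N$ has been reached for two reduced models.

- Duerinckx and Le Bihan [6] treat a model BBGKY hierarchy, without screening, truncated at a fixed order $m_0$. For $m_0\ge3$ they need $d\ge28m_0+70$ and a noise $\nu=\kappa/N$ with $\kappa$ large. They single out the truncation and the noise as assumptions that their method cannot remove. See [17] for an earlier result on a truncated hierarchy.
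- Bodineau and Le Bris [4] need no noise and allow $d\ge4$, but their background particles do not interact with each other.

In both cases the limit is the Landau equation, that is, $\varepsilon\equiv1$.

### 1.2. The size of the noise

Under free transport, a velocity diffusion of strength $\nu$ erases structures of unit size in time $\nu^{-1/3}$. On the other hand, the fluctuating force is expected to separate nearby trajectories exponentially on the timescale $N^{1/3}$.

When $\nu=\kappa/N$ with $\kappa$ large, the damping comes first. This favors perturbation theory, but the heat bath then dominates the collisions in (1.2). When $\nu\ll N^{-1}$, the limit is due to collisions alone, but the instability comes first. When $\nu\ll N^{-3}$, the damping time even exceeds the kinetic time. Our result covers all these regimes.

### 1.3. Main result

**Theorem 1.1.** *There is a universal constant $c_0>0$ with the following property. Let $\mathcal V\in C_c^\infty(\mathbb R^d)$ be radial and nonzero, with $\hat{\mathcal V}\ge0$ and $\beta\|\mathcal V\|_{L^1}\le\frac1{20}$. Let $\nu=\nu_N$ satisfy*

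$$\nu\ge N^{-c_0d},\qquad N\nu\to\kappa\in[0,\infty).$$

*Then, for every probability density $f^\circ$, the finite-dimensional distributions of $(V_0(N\tau))_{\tau\ge0}$ converge as $N\uparrow\infty$ to those of the diffusion with Fokker–Planck equation (1.2)–(1.3).*

*In particular, for every $K>1$ and $d\ge K/c_0$, the system (1.1) with $\nu=N^{-K}$ yields the linear Lenard–Balescu equation with $\kappa=0$.*

The proof has three main ingredients.

- *Thin sets of velocities.* We decompose the density according to the velocities on which it depends. A particle enters this decomposition with a spread-out velocity, so it is very unlikely to be aimed at another particle that has already entered.
- *Repeated projection.* At regular times we delete the components that contain such an aimed pair. The errors then add up, instead of being amplified.
- *A superharmonic weight.* Between projections, the collisions themselves make relative velocities diffuse. In large dimension this keeps them away from a collision course.

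**Remark 1.2** (Scope and limitations). We reach neither $\nu=0$ nor $d=3$: the hypotheses force $d\ge1/c_0$, and our $c_0$ is very small. The noise serves only to bound gradients of the density by powers of $1/\nu$, and the dimension must compensate for these powers. A high-temperature condition is also assumed in [7]; here it is used for the cluster expansion and the linearized Vlasov flow. Unlike [6], we obtain weak convergence and state no rate.

**Remark 1.3** (Related work). Adding a weak noise to a Hamiltonian system goes back to [13]. Our decomposition is Hoeffding's, taken conditionally on positions. It is a variant of the cumulant expansion of [3, 7], read as a random set as in [2]. Discarding a small bad part and bounding its future by contraction is familiar from [8], and stopping before a first recollision from [11]. Section 4 follows the perturbed test function method of [14].

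## 2. Strategy of the proof

Rescaling time, velocities and $\mathcal V$, we take $\beta=1$. Write $z_j=(x_j,v_j)$, let $F_j=-\frac1N\sum_l\nabla\mathcal V(x_j-x_l)$, and set

$$\mathcal A=\sum_j(v_j\cdot\nabla_{x_j}+F_j\cdot\nabla_{v_j}),\qquad\mathcal S_v=\sum_j(\Delta_{v_j}-v_j\cdot\nabla_{v_j}),\qquad\mathcal S_x=\sum_j(\Delta_{x_j}+F_j\cdot\nabla_{x_j}).$$

The generator of (1.1) is $\mathcal A+\nu\mathcal S_v$. Let $\mathbb P$ be the Gibbs measure of the whole system. It is proportional to $\frac{\mathfrak z^n}{n!}e^{-\mathcal H(z_0,\dots,z_n)}$, where $\mathcal H$ is the energy and $\mathfrak z$ the activity of the background. In $L^2(\mathbb P)$, the operator $\mathcal A$ is antisymmetric, while $\mathcal S_v=-\nabla_v^*\nabla_v$ and $\mathcal S_x=-\nabla_x^*\nabla_x$.

We denote by $E_j$ the average over $v_j$ against $M$ and put $Q_j=1-E_j$. Every function decomposes orthogonally as

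$$f=\sum_{S\subset\{0,\dots,n\}}f_S,\qquad f_S=\prod_{j\in S}Q_j\prod_{j\notin S}E_j\,f.$$

We call the particles in $S$ *excited*. The next two subsections are informal.

### 2.1. Incoming correlations

With suitable correctors, the kinetic equation reduces to a form of molecular chaos. The density should not depend on the velocities of distant particles that are about to meet the tagged one. We prove more, namely that no two excited particles are about to meet.

Since forces depend only on positions,

$$[Q_j,\mathcal A]f=v_j\cdot\nabla_{x_j}E_jf-E_j(v_j\cdot\nabla_{x_j}f+F_j\cdot\nabla_{v_j}f).\tag{2.1}$$

The right-hand side is affine in $v_j$, however rough $f$ may be. A newly excited particle is thus aimed at a given target, within an angle $\theta$, with probability about $\theta^{d-1}$. By the energy estimate, the number of excitations ever created is polynomial in $1/\nu$. Hence, if $\theta$ is a small negative power of $N$ and $d$ is large, no aimed pair is created directly.

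### 2.2. Reaching the kinetic time

Over a time of order $N$, the forces could still steer two excited particles towards each other. Chaos would exclude this, since the two velocities would then simply diffuse. However, a direct bootstrap loses a power of $N$ at each iteration.

We therefore impose chaos by a projection at regular times. For the projected evolution, chaos holds with an error that does not depend on earlier errors. The projection also nearly decreases the weighted norms that measure steering. Each projection then removes very little, and the true and projected evolutions stay close by contraction.

The projection does not preserve $L^\infty$ bounds, so atypical configurations must be removed by a killing term. This term has to be built so that it creates no aimed pairs.

### Notation

The symbols $C$ and $\lesssim$ allow constants depending on $d,\mathcal V,p_0,\kappa$ and on fixed times and test functions. **An exponent written $O(1)$ is always bounded by a universal constant.** A quantity is *negligible* if it is $O(N^{-m})$ for every $m$, and an event is *overwhelming* if its complement has negligible probability.

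We write $\mathbb E$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the expectation, scalar product and $L^2$ norm associated with $\mathbb P$, and $\langle a\rangle=(1+|a|^2)^{1/2}$. For a pair of particles $(j,l)$ we set $y=x_l-x_j$, taking the shortest representative, and $w=v_l-v_j$. We fix a smooth radial cutoff $\zeta$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

Our scales are

$$\ell=\log N,\qquad Y=N^{1/100},\qquad R=Y^{1/K_0},\qquad\rho=R^{1/20},$$

$$\theta=Y^{-4},\qquad r=Y^5,\qquad t_*=Y^{15},\qquad\lambda=Y^5/N,\qquad\nu'=\nu^{10},\qquad D=\nu^{-10}.$$

The universal constant $K_0$ is much larger than the finitely many exponents $O(1)$ that occur, none of which depends on it. We define $c_0$ by $N^{c_0}=\rho^{1/1000}$, so that

$$N\lesssim\nu^{-1}\le\rho^{d/1000},\qquad D\le\rho^{d/100}.\tag{2.2}$$

Throughout, $N$ is large. We mostly work with the generator

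$$\mathcal L=\mathcal A+\nu\mathcal S_v+\nu'\mathcal S_x,$$

whose last term is shown to be harmless in Lemma 5.1.

## 3. Equilibrium fluctuations

### 3.1. Polynomials in the fluctuation field

Since $\hat{\mathcal V}\ge0$, the potential $\mathcal V/N$ is stable with constant $b=\mathcal V(0)/2N$. The classical tree estimate ([16, Chapter 4], [15]) bounds its Ursell functions by

$$\int|\varphi_m|\,dx_2\dots dx_m\le e^{2bm}m^{m-2}\|e^{-\mathcal V/N}-1\|_{L^1}^{m-1}.$$

For activities up to $2N$, the Mayer series thus converge geometrically, with ratio at most $0.28$. The density $N$ is attained at some $\mathfrak z\in[N/2,2N]$. By the same references, the correlation functions $\varrho_p$ and their truncated versions satisfy

$$\varrho_2\lesssim N^2,\qquad\int|\varrho_p^T|\,dx_2\dots dx_p\lesssim_pN.\tag{3.1}$$

Let $\eta=\frac1N\sum_{j=0}^n\delta_{z_j}-M\,dz$. To a translation-invariant kernel $g(z_0,z_1,\dots,z_p)$ of degree $p$ we associate the polynomial

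$$[g]=\int g(z_0,\cdot)\,d\eta^{\otimes p}.$$

For example, $F_0=[g_0]$ with $g_0=\nabla\mathcal V(x_1-x_0)$. Lebesgue norms of kernels are taken for fixed $z_0$, with respect to $M\,dz$.

Eliminate $z_p,z_{p-1},\dots,z_1$ from $|g|$ in this order, each either by a supremum or by an integral against $\langle v\rangle M\,dz$, and then take the supremum over $z_0$. We denote by $\|g\|_{\rm mix}$ the largest of the $2^p$ numbers so obtained. A kernel is *tame* if $\|\nabla^mg\|_{\rm mix}\lesssim_mR^{(m+1)O(1)}$ for all $m$.

Let $\mathbb E^0=\mathbb E[\,\cdot\,|z_0]$. Until the end of Section 4 we assume $|v_0|\le\ell$, which is an overwhelming event. We write $X=\mathcal O(a)$ if $\mathbb E^0|X|^m\lesssim_ma^m$ for all $m$, and $\tilde{\mathcal O}(a)$ for $\mathcal O(R^{O(1)}a)$.

**Lemma 3.1.** *Let $g$ have degree $p$.*

1. *$[g]=\mathcal O(N^{-p/2}\|g\|_{\rm mix})$. If $p=1$, then also $[g]=\mathcal O(N^{-1/2}\|g\|_{L^2}+N^{-1}\|g\|_{L^\infty})$.*
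2. *If $p=2$, the variance of $[g]$ under $\mathbb E^0$ is $\lesssim N^{-2}\|g\|_{L^2}^2+N^{-3}\|g\|_{\rm mix}^2$.*
3. *If $p=1$, then*
$$N\,\mathbb E^0\big[F_0\otimes[g]\big]=\int\big((1+\mathcal V*)^{-1}\nabla\mathcal V\big)(y)\otimes E_1g\;dy+O(N^{-1}\|g\|_{\rm mix}).$$

*Proof.* By (3.1), the cumulant measures $\mathfrak c_m$ of the Gibbs point process are such that every one-variable marginal of $|\mathfrak c_m|$ is $\lesssim_mNM\,dz$. Moreover, $\mathbb E^0$ is the Palm expectation of this process.

Hence $N^p\mathbb E^0[g]$ is a sum over the partitions of $\{0,\dots,p\}$ with no singleton other than possibly $\{0\}$. The block containing $0$ carries a measure of bounded mass, and every other block carries a cumulant measure. There are at most $p/2$ other blocks.

Disintegrate each of these cumulant measures in increasing order of its variables, and integrate $z_p,\dots,z_1$ in turn. The first variable of a block costs $CN$ times an integral, and every other variable costs a supremum. Applied to tensor powers of $g$, this gives the first bound in (1). For $p=1$, a block of size $m\ge2$ costs at most $CN\|g\|_{L^2}^2\|g\|_{L^\infty}^{m-2}$, which gives the second.

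In (2), only the three pairings of the four variables can contribute more than $N^{-3}\|g\|^2_{\rm mix}$. One cancels against the squared mean. The other two are bounded by the Cauchy–Schwarz inequality.

For (3), put $\mathfrak h=\varrho_2^T/N$. Up to the stated error, the left-hand side is $\int(\nabla\mathcal V+\mathcal V*\nabla\mathfrak h)\otimes E_1g$. The equilibrium identity

$$N\nabla_1\varrho_2=-\nabla\mathcal V(x_1-x_2)\varrho_2-\int\nabla\mathcal V(x_1-x_3)\varrho_3\,dx_3,$$

together with (3.1) and the evenness of $\mathfrak h$, gives $\|(1+\mathcal V*)\nabla\mathfrak h+\nabla\mathcal V\|_{L^1}\lesssim N^{-1}$. The claim follows. ∎

### 3.2. The linearized dynamics

The chain rule gives the exact identity $\mathcal A[g]=[\mathcal A_0g]+[\mathcal A_+g]$, where

$$\mathcal A_0=v_0\cdot\nabla_{x_0}+\sum_{a=1}^p\mathsf L_a,\qquad\mathcal A_+g=\sum_{a=0}^p\nabla\mathcal V(x_{p+1}-x_a)\cdot\nabla_{v_a}g.$$

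Here $\mathsf L=(1+\mathcal V*E)(v\cdot\nabla_x)$ is the linearized Vlasov operator, and $E$ is the Maxwellian average. It is antisymmetric for the scalar product $\int g\,(1+\mathcal V*E)^{-1}g'\,M\,dz$, which is equivalent to that of $L^2$. The operator $\mathcal A_+$ preserves tameness.

For tame kernels of degree one or two,

$$\mathcal S_v[g]=\tilde{\mathcal O}(N^{-1/2}),\qquad\mathcal S_x[g]=\tilde{\mathcal O}(1).\tag{3.2}$$

Indeed, $\mathcal S_v$ acts on each variable of the kernel, speeds above $\ell$ contributing negligibly. It also produces terms in which two variables coincide, and these carry a factor $1/N$. Those terms and $\mathcal S_x[g]$ are integrals of tame kernels against products of $\eta$ and $\eta+M\,dz$. The proof of Lemma 3.1 bounds such integrals by $\tilde{\mathcal O}(1)$.

Testing the invariance of $\mathbb P$ with functions of $v_0$ gives, for every polynomial $X$,

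$$\mathbb E^0[\mathcal AX]=(\nabla_{v_0}-v_0)\cdot\mathbb E^0[F_0X].\tag{3.3}$$

**Lemma 3.2.** *Let $0\le t\le R^{O(1)}$ and $g_t=e^{t\mathcal A_0}g_0$.*

1. *The operator $e^{t\mathcal A_0}$ preserves tameness.*
2. *The operator $e^{t\mathsf L}$ is dominated by a positive operator $\mathsf P_t$ such that $\int_{B'\times\mathbb R^d}(\mathsf P_t1_B)M\,dz\lesssim|B||B'|\,t^{2-d}$ for all balls $B,B'$ and $t\ge1$.*
3. *If $|v_1|\le\ell$ and $|y+tw|\ge2\rho^2$, then $|g_t|\lesssim\langle t\rangle\rho^{-d}$. For $t\le R$, the contribution of $\{|y|\ge R^2\}$ to integrals of $g_t$ and its derivatives is negligible.*
4. *We have $N\int_0^R\mathbb E^0[F_0\otimes[g_t]]\,dt=A(v_0)+O(N^{-1/2})$, and the same holds for first derivatives in $v_0$.*

*Proof.* **Step 1: The resolvent kernel** (compare [9]). Let $\mathfrak m(t,k)=e^{-t^2|k|^2/2}$. Duhamel's formula reads

$$e^{t\mathsf L}g(x,v)=g(x+tv,v)+\int_0^t\sigma(s,x+(t-s)v)\,ds,\tag{3.4}$$

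where $\sigma$ solves a Volterra equation with Fourier kernel $\hat{\mathcal V}\partial_t\mathfrak m$ and source

$$\sigma_0(t,x)=\int v'\cdot\nabla\mathcal V(x-x'+tv')\,g(z')M(v')\,dz'.$$

Thus $\sigma=\sigma_0+\mathcal G*_{t,x}\sigma_0$, where

$$\mathcal G=\sum_{m\ge1}\mathcal V^{*m}*\mathcal G_m,\qquad\hat{\mathcal G}_m(t,k)=|k|\,e_m(t|k|),$$

and $e_m$ is the $m$-fold convolution on $\mathbb R^+$ of $e_1(s)=-se^{-s^2/2}$.

For small $\delta>0$ we have $\int e^{\delta s}|e_1|\le2$, so each derivative of $e_m$ is $O(2^me^{-\delta s})$. As $e_m$ extends to a smooth odd function, $|k|e_m(|k|)$ is a Schwartz function on $\mathbb R^d$. Its seminorms are $O(2^m)$ and it vanishes at $0$. Therefore $\mathcal G_m(t,x)=t^{-d-1}\mathcal G_m(1,x/t)$ has mean zero.

The function $\mathcal V^{*m}$ has $L^1$ norm at most $20^{-m}$ and support of radius $O(m)$. Summing over $m$, and using the mean-zero property for $t\le1$, we get

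$$|\mathcal G(t,x)|\lesssim_a\langle t\rangle^{-d}\big\langle x/\langle t\rangle\big\rangle^{-a}\qquad\text{for all }a.\tag{3.5}$$

On the torus these kernels are periodized, with negligible effect at the times considered.

**Step 2: Proof of (1)–(3).** Define $\mathsf P_t$ by taking absolute values of all kernels in Step 1. Its norm on $L^\infty$ and on $L^1(\langle v\rangle M\,dz)$ is $\lesssim\langle t\rangle^2$, and each derivative in (3.4) costs at most one more factor $\langle t\rangle$. Minkowski's inequality then gives (1).

Each term of $\mathsf P_t$ splits $t$ into at most three durations, one of which is at least $t/3$. Either (3.5) or a Gaussian velocity integral then provides a factor $t^{-d}$. This gives (2).

For $g=\nabla\mathcal V$ we have $\sigma=\mathcal G*_x\nabla\mathcal V$, and hence

$$g_t=\nabla\mathcal V(y+tw)+\int_0^t(\mathcal G*_x\nabla\mathcal V)(s,\,y+tw-sv_1)\,ds.$$

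Item (3) follows from (3.5), after splitting the integral at $s=\rho$.

**Step 3: Proof of (4).** The last formula also gives $|E_1g_t|\lesssim t^{1-d}$ on $\mathbb R^d$. By Lemma 3.1(3), up to an admissible error the left-hand side of (4) equals

$$\int_0^\infty\!\!\int(k\otimes k)\frac{\hat{\mathcal V}^2}{1+\hat{\mathcal V}}\,c(t,k)\cos(t\,k\cdot v_0)\,\frac{dk}{(2\pi)^d}\,dt,\qquad c=\mathfrak m+\mathfrak m*_t\hat{\mathcal G}.$$

The Laplace transform of $c$ is $\tilde c(p)=\tilde{\mathfrak m}/\varepsilon$, where $\varepsilon=1+\hat{\mathcal V}(1-p\tilde{\mathfrak m})$. At $p=i\omega$ this is the function $\varepsilon(k,\omega)$ of (1.3), and

$$\operatorname{Re}\tilde c=(1+\hat{\mathcal V})\frac{\operatorname{Re}\tilde{\mathfrak m}}{|\varepsilon|^2},\qquad\operatorname{Re}\tilde{\mathfrak m}=\pi\int\delta(\omega-k\cdot v_*)M(v_*)\,dv_*.$$

For $\operatorname{Re}p\ge0$ we have $|\tilde{\mathfrak m}|\lesssim|k|^{-1}$ and $|1-p\tilde{\mathfrak m}|\le\int|\partial_t\mathfrak m|\,dt=1$. Abel summation and dominated convergence therefore yield $A(v_0)$. A derivative in $v_0$ costs one factor $t$ and is treated in the same way. ∎

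In particular $|\varepsilon-1|\le\frac1{20}$. So $A$ lies between $(\frac{20}{21})^2$ and $(\frac{20}{19})^2$ times the Landau matrix. Since $\mathcal V$ is radial, the latter is a positive multiple of $M*\big(|v|^{-1}(\operatorname{Id}-\frac{v\otimes v}{|v|^2})\big)$. Consequently $A$ is bounded and positive definite, and

$$\operatorname{tr}A(v)\ge\tfrac d2\|A(v)\|_{\rm op},\qquad\operatorname{tr}A(v)\gtrsim\langle v\rangle^{-1}.\tag{3.6}$$

It is also smooth, by (1.3).

## 4. Construction of correctors

Define

$$g_\chi=\zeta(y/R^2)\,\zeta(v_0/\ell)\,\zeta(v_1/\ell)\int_0^Rg_t\,dt,\qquad g_\psi=g_0+\mathcal A_0g_\chi,\qquad\chi=[g_\chi],\qquad\psi=[g_\psi].$$

Both kernels are tame, and

$$\mathcal A(v_0+\chi)=\psi+[\mathcal A_+g_\chi].\tag{4.1}$$

The remainder $\psi$ essentially involves only the particles in the *collision tube*

$$\mathcal C=\Big\{(z_0,z_1):\ |v_0|,|v_1|\le\ell,\quad|y|\ge\rho^{15},\quad\min_{0\le t\le R}|y+tw|\le2\rho^2\Big\}.$$

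Let $J=\{i:\rho^{15}\le|x_i-x_0|\le R^2\}$ and $\mathbf E=\prod_{i\in J}E_i$. Fix $\alpha=R^{O(1)}N^{-1/2}$ with a large enough exponent. Writing $\odot$ for the symmetrized tensor product, set

$$\bar\psi=[g_\psi1_{\mathcal C}],\qquad\bar\chi=[g_\chi1_{\mathcal C\cup\{|y|<\rho^{15}\}}],$$

$$\psi^\circ=(1-\mathbf E)\big(\bar\psi\,1_{|\bar\psi|\le\alpha}\big),\qquad\Gamma^\circ=(1-\mathbf E)\big(\bar\psi\odot\bar\chi\;1_{|\bar\psi|,|\bar\chi|\le\alpha}\big).$$

A subscript $j$ denotes the same objects built around particle $j$.

We call a bounded function *$j$-adapted* if, for each $i\in J_j$ and with all other variables fixed, it is constant on $\{v_i:(z_j,z_i)\notin\mathcal C\}$. Both $\psi_j^\circ$ and $\Gamma_j^\circ$ have the form $G-\mathbf E_jG$ with $G$ $j$-adapted.

**Proposition 4.1.**

1. *With overwhelming probability,*
$$|v_0|\le\ell,\qquad|\chi|+|\nabla\chi|\le\alpha,\qquad|\mathcal L(v_0+\chi)-\psi^\circ|\le\alpha^2,\qquad\big|\psi^\circ\odot\chi-\Gamma^\circ-\tfrac1NA(v_0)\big|\le N^{-4/3},\tag{4.2}$$
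*where $\nabla$ is the gradient in all variables.*
2. *Let $\mathcal L_{\rm LB}=(\nabla-v)\cdot(\kappa\operatorname{Id}+A)\nabla$. For every $\phi\in C_c^\infty(\mathbb R^d)$ there is a function $\Phi$ such that, in $L^1(\mathbb P)$,*
$$\Phi=\phi(v_0)+o(1),\qquad\mathcal L\Phi=\tfrac1N\mathcal L_{\rm LB}\phi(v_0)+\psi^\circ\cdot\nabla\phi(v_0)+o(\tfrac1N).$$

*Proof.* **Step 1: Localization in the tube.** By Lemma 3.2(3), $g_\psi-g_R$ is negligible in $L^2$. The set $\{|y|<\rho^{15},\ |y+Rw|\le2\rho^2\}$ has measure $\lesssim\rho^{-3d}$. Using Lemma 3.2(3) again, with $\|g\|_{L^2}^2\le\|g\|_{L^1}\|g\|_{L^\infty}$ and (2.2), we find

$$\|g_\psi1_{\mathcal C^c}\|_{L^2}+\|g_\chi1_{\mathcal C^c}1_{|y|\ge\rho^{15}}\|_{L^2}\le N^{-10}.\tag{4.3}$$

Lemma 3.1(1) then shows that $\psi-\bar\psi$ and $\chi-\bar\chi$ are $\tilde{\mathcal O}(N^{-1})$.

Since $E_11_{\mathcal C}\le\rho^{-d}$, we also have $\mathbf E\bar\psi=[E_1(g_\psi1_{\mathcal C})]=\mathcal O(N^{-10})$. The truncations at level $\alpha$ act only on an event of negligible probability. Thus $\psi^\circ=\bar\psi+\mathcal O(N^{-10})$.

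**Step 2: Proof of (1).** The first three bounds follow from Step 1, Lemma 3.1, (3.2) and (4.1).

For the last one, the velocities are independent given the positions, so

$$\mathbf E(\bar\psi\odot\bar\chi)=\mathbf E\bar\psi\odot\mathbf E\bar\chi+N^{-2}\sum_{i\in J}\mathfrak k(z_0,x_i).$$

Here $\mathfrak k$ is the covariance in $v_1$ of the two kernels, and $\|\mathfrak k\|_{\rm mix}\le R^{O(1)}$. By Lemma 3.1, the right-hand side is a function of $v_0$ up to $\tilde{\mathcal O}(N^{-3/2})$. Up to the same error, it therefore equals $\mathbb E^0[\psi\odot\chi]$.

Apply (3.3) to $X=\chi\otimes\chi$ and use (4.1). This gives $\mathbb E^0[(\psi-F_0)\odot\chi]=\tilde{\mathcal O}(N^{-3/2})$, and Lemma 3.2(4) concludes.

**Step 3: Proof of (2).** Let $q=\mathcal A_+(g_\chi\cdot\nabla\phi)$. For a time $R'$ to be chosen, set

$$\Phi=\phi+\chi\cdot\nabla\phi+\Big[\int_0^{R'}\big(1-\tfrac t{R'}\big)e^{t\mathcal A_0}q\,dt\Big],\qquad\bar q=\frac1{R'}\int_0^{R'}e^{t\mathcal A_0}q\,dt.$$

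The kernel $q$ is supported within distance $3R^2$ of $x_0$. By Lemma 3.2(2), the invariant scalar product of $q$ with $e^{t\mathcal A_0}q$ is at most $R^{O(1)}(R^{4d}t^{2-d})^2$. This is at most $R^{-d}$ for $t\ge R^5$. By unitarity,

$$\|\bar q\|_{L^2}^2\lesssim R^{O(1)}/R'+R^{-d},$$

which tends to $0$ for a suitable $R'=R^{O(1)}$. With this choice,

$$\mathcal A\Phi=\psi\cdot\nabla\phi+[\bar q]+\tilde{\mathcal O}(N^{-3/2}).$$

By Lemma 3.1(2), $[\bar q]$ is a function of $v_0$ up to $o(1/N)$ in $L^1$.

The same is true of $\psi-\psi^\circ$. To see this, split the kernel $g_\psi1_{\mathcal C^c}$ according to whether it exceeds $N^{-10}$ in modulus. Lemma 3.1(1) handles the small part. By (4.3), the large part has $L^1$ norm at most $N^{-10}$. Since $\varrho_2\lesssim N^2$, only the contribution of particle $0$ itself remains.

Thus $\mathcal A\Phi-\psi^\circ\cdot\nabla\phi$ equals its own conditional mean given $v_0$, up to $o(1/N)$. We have $\mathbb E^0\psi^\circ=0$, and $\mathbb E^0F_0=0$ by symmetry. By (3.3) and Lemma 3.2(4), that mean is $\frac1N(\nabla-v)\cdot A\nabla\phi+o(\frac1N)$. Finally, (3.2) shows that the noise contributes $\nu\mathcal S_v\phi+o(\frac1N)$. ∎

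## 5. Auxiliary dynamics

Let $\Omega$ be the open set of positions such that $\max_j|F_j|<\rho N^{-1/2}$ and every closed unit ball contains fewer than $C_1N$ particles. For a large constant $C_1$, this event is overwhelming by Lemma 3.1 and exchangeability. On $\Omega$, the number $n$ is polynomial in $N$.

Fix times $0=\tau_0<\dots<\tau_m$ and functions $\phi^0,\dots,\phi^m\in C_c^\infty(\mathbb R^d)$ bounded by $1$.

### 5.1. Diffusion in position

**Lemma 5.1.** *Start the system from $\mathbb P$. The expectation of $\prod_i\phi^i(V_0(N\tau_i))$ changes by $O(\nu^{1/2})$ when the generator $\mathcal A+\nu\mathcal S_v$ is replaced by $\mathcal L$.*

*Proof.* Let $\varphi$ solve the backward equation for $\mathcal A+\nu\mathcal S_v$, and let $u$ be the forward density for $\mathcal L$. Both are multiplied by $\phi^i(v_0)$ at the times $N\tau_i$. They are bounded by $1$ and satisfy

$$\nu\int\|\nabla_v\varphi\|^2+\nu'\int\|\nabla_xu\|^2\lesssim1.$$

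Let $\vartheta(x)=(1-\operatorname{dist}(x,\Omega))_+$, for the Euclidean distance on configurations. Then $|\nabla\vartheta|\le1$, and $\|\nabla_xF\|_{\rm op}\lesssim1$ on the support of $\vartheta$. Differentiating $\langle u,\vartheta^2\varphi\rangle$ in time shows that the change to be estimated is, up to negligible terms,

$$\nu'\int\langle\nabla_xu,\vartheta^2\nabla_x\varphi\rangle\,dt.$$

It thus suffices to prove $\int\|\vartheta^2\nabla_x\varphi\|^2\lesssim\nu^{-9}$.

We use a localized form of Hérau's functional [10]. Put

$$p=\nabla_v\varphi,\qquad q=\nabla_x\varphi,\qquad a=\|\vartheta\nabla_vp\|,\qquad b=\|\vartheta^3\nabla_vq\|,\qquad e=\|\vartheta^2q\|.$$

Differentiate the equation, and integrate by parts in $v$ wherever $v\cdot\nabla_x\vartheta$ appears. In backward time,

$$\tfrac12\tfrac d{dt}\|\vartheta p\|^2\le-\nu a^2+(2a+e)\|p\|,\qquad\tfrac12\tfrac d{dt}\|\vartheta^3q\|^2\le-\nu b^2+6be+Ce\|p\|,$$

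$$\tfrac d{dt}\langle\vartheta^4p,q\rangle\ge e^2-4ae-2\nu ab-C(b+e+\|p\|)\|p\|.$$

Let $\mathcal F=\nu^{-4}\|\vartheta p\|^2-\langle\vartheta^4p,q\rangle+\nu^2\|\vartheta^3q\|^2$. It is comparable to the sum of its first and last terms, and Young's inequality gives

$$\tfrac d{dt}\mathcal F\le-\tfrac12e^2+C\nu^{-8}\|p\|^2.$$

Each multiplication replaces $\mathcal F$ by at most $C(\mathcal F+\nu^{-4})$. Integrating in time proves the claim. ∎

### 5.2. Killing atypical configurations

Let $B_j$ be the event that (4.2) fails for particle $j$. It depends only on the particles in $\mathcal I_j=\{i:|x_i-x_j|\le3R^2\}$. On $\Omega$ we have $|\mathcal I_j|\le\bar n:=R^{3d}$.

**Lemma 5.2.** *There is a function $0\le\Theta\le\bar n^4$ on $\{x\in\Omega\}$, with negligible mean, such that $\Theta\ge\frac12\bar n^4$ on every $B_j$ and, pointwise,*

$$\sum_l\|Q_l\Theta\|_{L^4(v_l)}+\sum_{j\ne l}\|Q_jQ_l\Theta\|_{L^4(v_j,v_l)}\le\bar n^{O(1)}.\tag{5.1}$$

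*The norms are taken against $M$ in the indicated variables.*

*Proof.* Let $\mathsf K_j=|\mathcal I_j|^{-1}\sum_{l\in\mathcal I_j}E_l$, and define

$$b_j=\Big(\sum_{a\ge0}2^{-a}\mathsf K_j^a1_{B_j}\Big)^{1/4},\qquad\Xi=\prod_j\big(1-\tfrac12b_j\big),\qquad\Theta=\bar n^4(1-\Xi).$$

We have $1_{B_j}\le b_j\le2^{1/4}$ and $\mathbb Eb_j^4\le2\mathbb P(B_j)$. This gives everything except (5.1).

From $\mathsf K_ib_i^4\le2b_i^4$ we get $E_lb_i^4\le2\bar n\,b_i^4$ for all $l$. Moreover, $b_i$ does not depend on $v_l$ unless $i\in\mathcal I_l$. Set $\mathfrak b=\sum_ib_i$ and $\mathfrak b_l=\sum_{i\in\mathcal I_l}b_i$. The factors of $\Xi$ with $i\notin\mathcal I_j\cup\mathcal I_l$ have product at most $\mathfrak e=\min(1,e^{2\bar n-\mathfrak b/2})$. Hence

$$\|Q_l\Xi\|_{L^4(v_l)}\lesssim\bar n\,\mathfrak e\,\mathfrak b_l,\qquad\|Q_jQ_l\Xi\|_{L^4(v_j,v_l)}\lesssim\bar n\,\mathfrak e\times\begin{cases}\mathfrak b_j\mathfrak b_l&\text{if }\mathcal I_j\cap\mathcal I_l=\varnothing,\\ \mathfrak b_j+\mathfrak b_l&\text{otherwise.}\end{cases}$$

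For given $j$, the second case occurs for at most $\bar n^2$ values of $l$. We conclude using $\sum_l\mathfrak b_l\le\bar n\mathfrak b$ and $\mathfrak e(\mathfrak b+\mathfrak b^2)\lesssim\bar n^2$. ∎

Let $T_t^0$ be the semigroup acting on densities for the diffusion $\mathcal L$ killed when it leaves $\Omega$. Let $T_t$ be the same semigroup with additional killing at rate $\Theta$. Thus $T_tf$ is the weak solution of

$$\partial_tf=(-\mathcal A+\nu\mathcal S_v+\nu'\mathcal S_x-\Theta)f,\qquad f|_{\partial\Omega}=0.$$

The projections $Q_j$ commute with $\mathcal S_v$, with $\mathcal S_x$ and with the boundary condition. Both semigroups are sub-Markovian and satisfy

$$(T_tf)^2\le T_t(f^2),\qquad\|T_tf\|^2+2\int_0^t\big(\nu\|\nabla_vT_sf\|^2+\nu'\|\nabla_xT_sf\|^2\big)ds\le\|f\|^2.\tag{5.2}$$

We shall use two more facts.

**(K)** *The stationary process is killed before time $CN$ with negligible probability.* For the rate $\Theta$, this follows from Lemma 5.2. For the exit from $\Omega$, use a union bound on a polynomially fine time grid, with the thresholds of $\Omega$ halved, and the modulus of continuity of the paths.

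**(F)** *Pairs move almost freely for times $t\le2t_*$.* More precisely, from any starting point and outside an event of probability $e^{-N^{1/5}}$, a surviving path with $|w(t)|\le2\ell$ satisfies

$$|w(t)-w(0)|\le N^{-3/10},\qquad|y(t)-y(0)-tw(0)|\le1.$$

Likewise, a speed at most $\ell$ at time $t$ was at most $2\ell$ at time $0$. This follows from the force bound in $\Omega$, from $\nu\lesssim1/N$, and from Gaussian tails.

## 6. Absence of incoming correlations

In this section all functions are supported in $\{x\in\Omega\}$.

### 6.1. The projection

A pair $(j,l)$ is *incoming* if $|w|\le3\ell$ and $|y+sw|\le\theta s$ for some $s\in[r,3t_*]$. Its indicator $I_{jl}$ is symmetric in $(j,l)$ and satisfies

$$E_lI_{jl}\le\mathfrak p:=\theta^{d/2}.$$

Let $\pi_S$ be the indicator that $|S|\le D$ and that $S$ contains no incoming pair. Define

$$\Pi f=\sum_S(\pi_Sf_S)_S,\qquad\|f\|_D^2=\sum_{|S|\le D}\|f_S\|^2.$$

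The operator $\Pi$ commutes with every $Q_j$ and satisfies $0\le\Pi\le1$ in $L^2$. Its norm on $L^\infty$ is at most $\sum_{|S|\le D}4^{|S|}\le e^{CD\ell}$. The next lemma shows that it is almost a projection.

**Lemma 6.1.**

1. $\|f-\Pi f\|^2\le D^{-1}\|\nabla_vf\|^2+\sum_{j\ne l}\|I_{jl}Q_jQ_lf\|^2$.
2. *For every $j$, we have $\sum_{i\ne j}\|I_{ji}Q_i\Pi f\|^2\lesssim D^3\mathfrak p\|f\|_D^2$.*
3. *If $f=Q_jQ_lf$ and $h=h(z_j,z_l)$, then $|\langle\Pi f,h(f-\Pi f)\rangle|\lesssim D\mathfrak p^{1/2}\|h\|_\infty\|f\|_D^2$.*

*Proof.* For a weight $h(z_j,z_l)$, the components $f_S$ with $S\supset\{j,l\}$ remain orthogonal in $L^2(h\,d\mathbb P)$.

Item (1) then follows from $\|f-\Pi f\|^2\le\sum_S\|(1-\pi_S)f_S\|^2$ and from the Gaussian Poincaré inequality $\sum_S|S|\|f_S\|^2\le\|\nabla_vf\|^2$.

For $i\in S$ and $|S|\le D$, we have $E_i(\pi_{S\setminus i}f_S)=0$ and $|\pi_S-\pi_{S\setminus i}|\le\sum_{i'\in S\setminus i}I_{ii'}$. Hence

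$$\|(\Pi f)_S-\pi_Sf_S\|^2\le\sum_{i\in S}\|E_i(\pi_Sf_S)\|^2\le D^2\mathfrak p\|f_S\|^2.$$

Since $\pi_S(1-\pi_S)=0$, this gives (3).

For (2), split $\Pi f=Q_j\Pi f+E_j\Pi f$. For the first part, use the last estimate and the identity $I_{ji}\pi_S=0$ for $S\supset\{i,j\}$. For the second, use $E_jI_{ji}\le\mathfrak p$. ∎

### 6.2. Chaos after a projection

**Lemma 6.2.** *Let $g=\Pi g'$ satisfy $|g|\le e^{ND}$, let $G$ be $j$-adapted, and let $r\le t\le2t_*$. Then*

$$\big|\langle T_t^0(g^2),\,G-\mathbf E_jG\rangle\big|\le\rho^{-d}\|G\|_\infty\big(\|g'\|_D^2+e^{-N}\big).$$

*Proof.* **Step 1: Duhamel's formula.** Set $m_t=T_t^0(g^2)$. Write $G-\mathbf E_jG=\sum_{i\in J_j}Q_iG_i$, where $G_i$ is $G$ averaged over the preceding indices of $J_j$. Since $G_i$ is constant in $v_i$ outside the tube, the left-hand side is at most

$$2\|G\|_\infty\sum_i\|1_{\mathcal C}(z_j,z_i)Q_im_t\|_{L^1}.$$

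By Duhamel's formula and (F), the last sum is bounded by

$$\sum_i\|c_i^t\,Q_i(g^2)\|_{L^1}+\int_0^t\sum_i\|c_i^{t-s}\,[Q_i,\mathcal A]m_s\|_{L^1}\,ds.\tag{6.1}$$

Here $c_i^s$ is $e^{-N^{1/5}}$ plus the indicator that $|v_i|\le2\ell$, $|w|\le3\ell$, and $|y+uw|\le3\rho^2$ for some integer $u\in[s+\rho^{14},\,s+R+1]$.

For each $u$, this concerns $\lesssim N(\ell u)^d$ particles. For each of them, the admissible velocities have measure $\lesssim(\rho^2/u)^d$. Hence $p_i=\sup_{v_j}E_ic_i^s$ satisfies

$$\sum_ip_i\le\rho^{3d},\qquad\Big(\sum_ip_i^2\Big)^{1/2}\le\rho^{-4d}.\tag{6.2}$$

**Step 2: The initial term.** Since $t\ge r$, we have $c_i^t\le I_{ji}+e^{-N^{1/5}}$. Use the identity

$$Q_i(g^2)=2\,E_ig\,Q_ig+(Q_ig)^2-E_i\big((Q_ig)^2\big).$$

The Cauchy–Schwarz inequality, (6.2) and Lemma 6.1(2) bound the first sum in (6.1) by $C(\rho^{3d}D^3\mathfrak p)^{1/2}\|g'\|_D^2$.

**Step 3: The source term.** Let $\delta=e^{-N}$ and $\mathcal J_s=\mathbb E\big[|\nabla m_s|^2/(m_s+\delta)\big]$. A Gaussian integration by parts gives

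$$\mathbb E\Big[(m_s+\delta)\sum_ip_i^2\langle v_i\rangle^2\Big]\lesssim\rho^{-8d}\big(\|g\|^2+\delta+\mathcal J_s\big).$$

By (2.1) and the Cauchy–Schwarz inequality, the integrand in (6.1) is therefore

$$\lesssim\ell\sum_i\mathbb E\big[p_i\langle v_i\rangle|\nabla_{z_i}m_s|\big]\lesssim\ell\rho^{-4d}\big(\|g\|^2+\delta+\mathcal J_s\big).$$

Testing the equation for $m$ with $\log(1+m/\delta)$, which vanishes on $\partial\Omega$, gives

$$\nu'\int_0^t\mathcal J_s\,ds\le\|g\|^2\log\big(1+\|g\|_\infty^2/\delta\big)\le3ND\|g\|^2.$$

The claim now follows from (2.2). ∎

### 6.3. A superharmonic weight

Let $\gamma=d/10$ and $h_*=Y^{-\gamma}$. Define

$$h(y,w)=h_*+\zeta\Big(\frac{8y}L\Big)\exp\Big(-\frac{y\cdot w}{\langle y\rangle\langle w\rangle^2}\Big)\langle w\rangle^{-2\gamma}\int_r^\infty e^{-s/N}\Big\langle\frac{w+y/s}\theta\Big\rangle^{-2\gamma}ds,$$

and write $h_{jl}$ for its value on the pair $(j,l)$. The integral detects a collision course. The exponential is a Morawetz factor, which decreases while a nearby pair separates.

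**Lemma 6.3.**

1. *We have $\ell^{-d}I_{jl}\le h_{jl}\lesssim N$. Moreover $\|h_{jl}\|_{L^2(v_l)}\lesssim h_*$, and likewise in $v_j$.*
2. *We have $|\nabla^mh|\lesssim\theta^{-m}h$ for $m\le3$, and $|w||\nabla h|\lesssim Y\theta^{-1}h$.*
3. *For $|u|\le4\alpha$,*
$$(w+u)\cdot\nabla_yh\le\lambda h-\frac{|w|^2}{2\langle y\rangle^3\langle w\rangle^2}(h-h_*).$$
4. *If $a=A(v)+A(v')+2N\nu\operatorname{Id}$ with $|v|,|v'|\le\ell$, then $\frac1Na:\nabla_w^2h\le-10\lambda h+h_*$.*

*Proof.* Write $K(\xi)=\langle\xi\rangle^{-2\gamma}$ with $\xi=(w+y/s)/\theta$. Where $|y|\ge L/8$, either $s\ge N^{3/2}$ or $\langle w\rangle\langle\xi\rangle\gtrsim N^{1/2}$. Terms with a derivative on $\zeta$ are therefore $\lesssim N^{2-\gamma}\langle w\rangle^{-1}$, and we may ignore them.

For an incoming pair, $|\xi|\le2$ on a unit interval of times $s$. Also $\|K\|_{L^2(v_l)}\lesssim\theta^{2\gamma}$, because $4\gamma<d$. This proves (1). Item (2) follows by differentiation, noting that $|w||\nabla h|\le h_*$ for $|w|\ge Y$.

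For (3), we compute

$$(w+u)\cdot\nabla_yK-\partial_sK=\frac1s\Big(\xi+\frac u\theta\Big)\cdot\nabla K\le\frac{\gamma|u|^2}{2\theta^2s}K.$$

After integration by parts in $s$, the term $\partial_sK$ contributes at most $h/N$. Since $\langle y\rangle^{-3}\le\nabla^2\langle y\rangle\le1$, the derivative of the Morawetz exponent is

$$-\frac{(w+u)\cdot\nabla^2\langle y\rangle\,w}{\langle w\rangle^2}\le-\frac{|w|^2}{2\langle y\rangle^3\langle w\rangle^2}+\frac{|u|^2}2.$$

It remains to note that $N^{-1}+\alpha^2/(\theta^2r)\ll\lambda$.

For (4), (3.6) gives $(2\gamma+2)\|a\|_{\rm op}\le\frac12\operatorname{tr}a$. Hence

$$a:\nabla^2K\le-\gamma\,(\operatorname{tr}a)\,\langle\xi\rangle^{-2}K.$$

Since $\langle\xi\rangle^{-2}K\ge Y^{-2}(K-Y^{-2\gamma})$, we obtain, for some $c>0$,

$$a:\nabla_w^2h\le-c\,\ell^{-1}Y^6(h-2h_*)+CY^4h.$$

This implies (4). ∎

Items (2) and (3) give $\mathcal Lh_{jl}\le N^{-2/5}h_{jl}$ on $\Omega$. Consequently,

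$$(T_s^0)^*h_{jl}\le2h_{jl}\qquad\text{for }s\le2t_*.\tag{6.3}$$

After a projection, this crude bound improves to a strict contraction.

**Proposition 6.4.** *There is a weight $\tilde h_{jl}$ with $|\tilde h_{jl}-h_{jl}|\lesssim r\alpha\theta^{-1}h_{jl}$ and the following property. Let $g=\Pi g'$ with $g'=Q_jQ_lg'$ and $|g|\le e^{ND}$. Then, for $t\in[t_*,t_*+1]$,*

$$(1+\lambda t_*)\,\mathbb E\big[\tilde h_{jl}(T_tg)^2\big]\le\mathbb E\big[\tilde h_{jl}\,g^2\big]+\rho^{-d/2}\big(\|g'\|_D^2+e^{-N}\big).$$

*Proof.* **Step 1: A pointwise inequality.** Let $\hat\chi_j=\chi_j\,\zeta(\chi_j/\alpha)$, and define

$$H=h(y,\,w+\hat\chi_l-\hat\chi_j),$$

$$\Psi=1_{|y|\ge4R^2}\Big(\psi_l^\circ\cdot\nabla_wh(y,w-\hat\chi_j)-\psi_j^\circ\cdot\nabla_wh(y,w+\hat\chi_l)+(\Gamma_j^\circ+\Gamma_l^\circ):\nabla_w^2h(y,w)\Big).$$

Then $|H-h|+|\Psi|\lesssim\alpha\theta^{-1}h$. Let $\Sigma=\{|y|<4R^2,\ |w|\le\theta/2\}$. We claim that, on $\Omega$,

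$$\mathcal LH\le-8\lambda h+\Psi+\tfrac14\Theta h+h1_\Sigma+h_*.\tag{6.4}$$

On $B_j\cup B_l$, we use that $g_\chi$ has compact support in $(y,v_0,v_1)$ and that each corrector involves at most $\bar n$ particles. With Lemma 6.3(2)–(3), this gives $\mathcal LH\le\bar n^3h$. So (6.4) holds there by Lemma 5.2.

Outside $B_j\cup B_l$, the bounds (4.2) and the chain rule give

$$\mathcal LH=\big(w\cdot\nabla_yh+(\psi_l^\circ-\psi_j^\circ)\cdot\nabla_wh\big)(y,\,w+\chi_l-\chi_j)+2\nu\Delta_wh+o(\lambda)h,$$

because $\alpha^2/\theta\ll\lambda$. There are three cases.

- If $|y|\ge4R^2$, expand $\nabla_wh$ to first order in $\chi_l$ in the term containing $\psi_l^\circ$, and in $\chi_j$ in the other term. The last bound in (4.2) and Lemma 6.3(3) yield
$$\mathcal LH\le(1+o(1))\lambda h+\Psi+\tfrac1N\big(A(v_j)+A(v_l)+2N\nu\operatorname{Id}\big):\nabla_w^2h.$$
Lemma 6.3(4) then gives (6.4).
- If $|y|<4R^2$ and $|w|>\theta/2$, Lemma 6.3(3) provides the term $-N^{-1/10}(H-h_*)$. It absorbs all other terms, which are $O(\alpha\theta^{-1}h)$.
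- On $\Sigma$, we simply have $\mathcal LH\le\frac12h$.

**Step 2: Integration.** Lemma 6.2 applies only after a delay $r$, so we set

$$\tilde h=H+\int_0^r(T_s^0)^*\Psi\,ds.$$

By (6.3), this weight is as close to $h$ as stated. Let $m_s=T_s(g^2)$ and $\mathcal Y(s)=\langle m_s,\tilde h\rangle$. Since $H\ge0$, Itô's formula and (6.4) give

$$\mathcal Y(t)-\mathcal Y(0)\le\int_0^t\Big\langle m_s,\,-8\lambda h-\tfrac12\Theta h+(T_r^0)^*\Psi+h1_\Sigma+h_*\Big\rangle ds.\tag{6.5}$$

Comparing $T_s$ with $T_s^0$ by Duhamel's formula, we have

$$\langle m_s,(T_r^0)^*\Psi\rangle=\langle T_{s+r}^0(g^2),\Psi\rangle-\int_0^s\big\langle\Theta m_{s'},(T^0_{s-s'+r})^*\Psi\big\rangle ds'.$$

By (6.3), the last term is at most $C\alpha\theta^{-1}\int_0^t\langle m_{s'},\Theta h\rangle ds'$. Since $t_*\alpha\theta^{-1}\ll1$, the killing term in (6.5) absorbs it.

For $|y|\ge4R^2$, the coefficients of $\psi_j^\circ$ and $\Gamma_j^\circ$ in $\Psi$ do not depend on the velocities in $J_j$, and similarly for $l$. So Lemma 6.2 applies to each term of $\langle T^0_{s+r}(g^2),\Psi\rangle$.

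By (F), a pair that lies in $\Sigma$ at time $s$ was incoming at time $0$, since then $|y(0)+(s+r)w(0)|\le\theta r$. Hence Lemma 6.1(2) gives

$$\langle m_s,h1_\Sigma\rangle\lesssim ND^3\mathfrak p\|g'\|_D^2.$$

Finally, (6.3) implies $\langle m_s,h\rangle\ge\frac14\mathcal Y(t)$ for $s\le t$. We insert these bounds into (6.5) and use $(T_tg)^2\le m_t$. ∎

### 6.4. Creation of excited pairs

**Lemma 6.5.** *Let $f=\Pi f'$ with $\|f\|\le1$, let $t\le2t_*$, and let $\phi=\phi(v_0)$ satisfy $|\phi|\le1$. Then*

$$\sum_{j\ne l}\mathbb E\Big[h_{jl}\,\big|Q_jQ_l(\phi T_tf)-\phi\,T_tQ_jQ_lf\big|^2\Big]\le\rho^{-d}.$$

*Proof.* Write $f_s=T_sf$, and note that $N$, $D$ and $1/\nu'$ are at most $\bar n$.

**Step 1: One particle.** By (2.1), on $\Omega$,

$$|[Q_l,\mathcal A]f_s|^2\lesssim\langle v_l\rangle^2E_l|\nabla_{z_l}f_s|^2.\tag{6.6}$$

We also have $[Q_l,\Theta]f_s=(Q_l\Theta)E_lf_s-E_l(\Theta Q_lf_s)$. These two commutators are the source terms in the equation for $Q_lf_s$. Using (5.1), (5.2) and $\sum_l\|Q_lf\|^2\le D$, the energy estimate for this equation gives

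$$\sup_{s\le t}\sum_l\|Q_lf_s\|^2+\int_0^t\sum_l\|\nabla Q_lf_s\|^2\,ds\le\bar n^{O(1)}.\tag{6.7}$$

**Step 2: Two particles.** The source terms for $Q_jQ_lf_s$ are

$$[Q_jQ_l,\mathcal A]f_s=[Q_j,\mathcal A]Q_lf_s+[Q_l,\mathcal A]Q_jf_s$$

and

$$[Q_jQ_l,\Theta]f_s=(Q_jQ_l\Theta)E_jE_lf_s+Q_l\big((Q_j\Theta)E_jQ_lf_s\big)+Q_j\big((Q_l\Theta)E_lQ_jf_s\big)-(E_j+E_lQ_j)(\Theta Q_jQ_lf_s).$$

Write the outer projections in the two middle terms as $1-E_l$ and $1-E_j$. Then, by (6.6) and (5.1), every term is controlled in $L^4$ with respect to at least one of $v_j,v_l$. Hölder's inequality in that variable and Lemma 6.3(1) gain a factor $h_*$. For instance,

$$\sum_j\mathbb E\big[h_{jl}|(Q_j\Theta)E_jQ_lf_s|^2\big]\lesssim h_*\,\mathbb E\Big[|Q_lf_s|^2\sum_j\|Q_j\Theta\|_{L^4(v_j)}^2\Big]\le\bar n^{O(1)}h_*\|Q_lf_s\|^2.$$

With (6.7) and the Gaussian Poincaré inequality, we obtain

$$\int_0^t\sum_{j\ne l}\mathbb E\big[h_{jl}\,|[Q_jQ_l,\mathcal A+\Theta]f_s|^2\big]ds\le\bar n^{O(1)}h_*.$$

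Duhamel's formula, (5.2) and (6.3) give a bound of the same form for $[Q_jQ_l,T_t]f$.

The commutator with $\phi$ vanishes unless $0\in\{j,l\}$. In that case we use $|[Q_0,\phi]Q_lf_t|\le2E_0|Q_lf_t|$ and argue in the same way. Finally, $\bar n^{O(1)}h_*=R^{d\,O(1)}R^{-dK_0/10}\le\rho^{-d}$. ∎

## 7. Error analysis

### 7.1. The projected evolution

We define times $t_k$ and functions $f_k=\Pi f_k'$ inductively. Start from $t_0=0$ and $f_0=f_0'=\phi^0(v_0)1_\Omega$. Given $t_k$ and $f_k$, use (5.2) to choose $t_{k+1}\in[t_k+t_*,\,t_k+t_*+1]$ with

$$\nu\|\nabla_vT_{t_{k+1}-t_k}f_k\|^2\le1.$$

Then set

$$f_{k+1}'=\phi_{k+1}(v_0)\,T_{t_{k+1}-t_k}f_k,$$

where $\phi_{k+1}=\phi^i$ if $t_k<N\tau_i\le t_{k+1}$ for some $i$, and $\phi_{k+1}=1$ otherwise. We stop after time $N\tau_m$, so there are $O(N/t_*)$ steps. Thus $\|f_k\|\le1$ and $|f_k|\le e^{ND/2}$.

Let $u_t$ be the density for the diffusion $\mathcal L$, without killing or projection, started from $\phi^0(v_0)$ and multiplied by $\phi_k(v_0)$ at each time $t_k$ with $k\ge1$. It satisfies $|u_t|\le1$.

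**Proposition 7.1.** *For all $k$, we have $\|u_{t_k}-f_k\|\le N^{-3}$.*

*Proof.* Define

$$\mathcal E_k=\sum_{j\ne l}\mathbb E\big[\tilde h_{jl}|Q_jQ_lf_k|^2\big],$$

and define $\mathcal E_k'$ likewise with $f_k'$. Then $\mathcal E_0=0$.

**Step 1: Evolution.** We have $\sum_{j\ne l}\|Q_jQ_lf_k'\|_D^2\le D^2$. Proposition 6.4 and Lemma 6.5 therefore give

$$\big((1+\lambda t_*)\,\mathcal E_{k+1}'\big)^{1/2}\le\mathcal E_k^{1/2}+C\rho^{-d/5}.\tag{7.1}$$

**Step 2: Projection.** Let $g'=Q_jQ_lf_{k+1}'$, $g=\Pi g'$ and $e=g'-g$. Completing the square in $e$, we find

$$\mathbb E[\tilde h\,g'^2]=\mathbb E[\tilde h\,g^2]+\mathbb E[\tilde h\,e^2]+2\langle g,(\tilde h-h)e\rangle+2\langle g,he\rangle\ge\big(1-C(r\alpha/\theta)^2\big)\mathbb E[\tilde h\,g^2]-2|\langle g,he\rangle|.$$

Lemma 6.1(3) bounds the last term. Moreover,

$$(r\alpha/\theta)^2=R^{O(1)}Y^{18}/N\ll Y^{20}/N=\lambda t_*.$$

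Summing over pairs gives

$$\mathcal E_{k+1}\le(1+\lambda t_*)\,\mathcal E_{k+1}'+\rho^{-d}.\tag{7.2}$$

**Step 3: Conclusion.** By (7.1) and (7.2), $\mathcal E_{k+1}^{1/2}\le\mathcal E_k^{1/2}+C\rho^{-d/5}$. Hence $\mathcal E_k'\le N^2\rho^{-2d/5}$ for all $k$. Lemma 6.1(1), Lemma 6.3(1) and the choice of $t_k$ now give

$$\|f_k'-f_k\|^2\lesssim(\nu D)^{-1}+\ell^d\mathcal E_k'\lesssim N^{-9}.$$

Both $T_t$ and the multiplications are contractions, so these defects add up to at most $N^{-7/2}$. Since $u$ is bounded, (K) shows that the killing changes it by a negligible amount. ∎

### 7.2. Proof of Theorem 1.1

**Step 1: Reductions.** Under $\mathbb P$, the law of the background given $z_0$ has density $\frac{\mathfrak z}N\exp(-\frac1N\sum_{j\ge1}\mathcal V(x_0-x_j))$ with respect to its Gibbs measure. By (3.1), this density is bounded in $L^2$ and its logarithm has variance $O(1/N)$. It therefore tends to $1$ in $L^1$.

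By approximation in total variation and linearity, it suffices to find the limit of

$$\mathbb E\prod_{i=0}^m\phi^i(V_0(N\tau_i))$$

for the stationary process. Lemma 5.1 allows us to use the generator $\mathcal L$. Since $V_0$ changes by $o(1)$ in probability over a time $2t_*$, we may also replace each $N\tau_i$ by the first $t_k\ge N\tau_i$. We must then identify the limit of

$$\bar u_\tau=\mathbb E[u_{N\tau}\,|\,v_0].$$

**Step 2: The incoming term.** Let $\phi\in C_c^\infty(\mathbb R^d)$. Outside a set of times of length $O(r)$, there is $k$ such that $t-t_k\in[r,2t_*]$ and no nontrivial multiplication occurs in $(t_k,t]$. By Proposition 7.1 and (K),

$$\|u_t-T^0_{t-t_k}f_k\|\lesssim N^{-3}.$$

Apply Lemma 6.2 with $g'=1_\Omega\pm f_k'$, and use $4f_k=(1_\Omega+f_k)^2-(1_\Omega-f_k)^2$. This gives

$$|\langle u_t,\psi^\circ\cdot\nabla\phi(v_0)\rangle|\lesssim N^{-3}.$$

The exceptional times contribute $O(r\alpha)=o(1)$ to the time integral of this quantity.

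**Step 3: The limit equation.** Test the equation for $u$ with the function $\Phi$ of Proposition 4.1(2). Between two nontrivial multiplications, we obtain, uniformly in $\tau<\tau'$,

$$\int(\bar u_{\tau'}-\bar u_\tau)\,\phi\,M\,dv=\int_\tau^{\tau'}\!\!\int\bar u_\sigma\,\mathcal L_{\rm LB}\phi\;M\,dv\,d\sigma+o(1).$$

The functions $\bar u_\tau$ are bounded by $1$. Along subsequences, they thus converge weakly to a bounded weak solution of $\partial_\tau\bar u=\mathcal L_{\rm LB}\bar u$, which is multiplied by $\phi^i$ at each time $\tau_i$.

The matrix $\kappa\operatorname{Id}+A$ is smooth, bounded and positive definite. Hence $\mathcal L_{\rm LB}$ is essentially self-adjoint on $C_c^\infty$ in $L^2(M\,dv)$, and this solution is unique. The expectation in Step 1 therefore converges to

$$\int\phi^m\,e^{(\tau_m-\tau_{m-1})\mathcal L_{\rm LB}}\Big(\phi^{m-1}\cdots e^{\tau_1\mathcal L_{\rm LB}}\phi^0\Big)\,M\,dv.$$

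This is the corresponding expectation for the diffusion generated by $\mathcal L_{\rm LB}$, whose Fokker–Planck equation is (1.2). ∎

## References

1. R. Balescu, Irreversible processes in ionized gases, *Phys. Fluids* 3 (1960).
2. I. Benjamini, G. Kalai, O. Schramm, Noise sensitivity of Boolean functions and applications to percolation, *Publ. Math. IHÉS* 90 (1999).
3. T. Bodineau, I. Gallagher, L. Saint-Raymond, From hard sphere dynamics to the Stokes–Fourier equations: an $L^2$ analysis of the Boltzmann–Grad limit, *Ann. PDE* 3 (2017).
4. T. Bodineau, P. Le Bris, Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas, arXiv:2602.16440.
5. M. Duerinckx, On the size of chaos via Glauber calculus in the classical mean-field dynamics, *Comm. Math. Phys.* 382 (2021).
6. M. Duerinckx, C. Le Bihan, Lenard–Balescu thermalization: rigorous derivation from a toy model, arXiv preprint (November 2025).
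7. M. Duerinckx, L. Saint-Raymond, Lenard–Balescu correction to mean-field theory, *Probab. Math. Phys.* 2 (2021).
8. L. Erdős, H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schrödinger equation, *Comm. Pure Appl. Math.* 53 (2000).
9. D. Han-Kwan, T. T. Nguyen, F. Rousset, Asymptotic stability of equilibria for screened Vlasov–Poisson systems via pointwise dispersive estimates, arXiv:1906.05723.
10. F. Hérau, Short and long time behavior of the Fokker–Planck equation in a confining potential and applications, *J. Funct. Anal.* 244 (2007).
11. H. Kesten, G. C. Papanicolaou, A limit theorem for stochastic acceleration, *Comm. Math. Phys.* 78 (1980).
12. A. Lenard, On Bogoliubov's kinetic equation for a spatially homogeneous plasma, *Ann. Physics* 10 (1960).
13. S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, *Comm. Math. Phys.* 155 (1993).
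14. G. C. Papanicolaou, D. Stroock, S. R. S. Varadhan, Martingale approach to some limit theorems, *Duke Univ. Math. Ser.* III (1977).
15. S. Poghosyan, D. Ueltschi, Abstract cluster expansion with applications to statistical mechanical systems, *J. Math. Phys.* 50 (2009).
16. D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin, 1969.
17. J. J. L. Velázquez, R. Winter, From a non-Markovian system to the Landau equation, *Comm. Math. Phys.* 361 (2018).
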